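# The exact Wasserstein rate in the martingale central limit theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider martingales in $\mathbb R^d$ with increments bounded by $\beta$ and with conditional covariances summing to a fixed matrix $\Sigma$. We show that their worst-case $W_1$ and $W_2$ distances to $N(0,\Sigma)$ equal $\beta\sqrt{\log\det(I+\Sigma/\beta^2)}$ up to absolute constants. In the usual scaling the rate is $\sqrt{\log n/n}$. This improves the best known rate $\log n/\sqrt n$ and shows that $n^{-1/2}$ is unattainable, already for $d=1$. A second dimension-free inequality gives the same rate in $W_p$ for unbounded increments and random quadratic variation. We apply it to nonlinear averaged stochastic gradient descent (SGD).

## 1. Introduction

Let $X_1,\dots,X_n\in\mathbb R^d$ be square-integrable martingale differences for a filtration $(\mathcal F_k)$, with $\mathcal F_0$ trivial. Write
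$$E_k=E[\,\cdot\mid\mathcal F_k],\qquad S=\sum_kX_k,\qquad \Sigma=\operatorname{Cov}S,\qquad V_k=E_{k-1}X_kX_k^\top .$$
A standard hypothesis is
$$\sum_{k=1}^nV_k=\Sigma\quad\text{a.s.}\tag{Q}$$
We write $|\cdot|$ for the Euclidean or Frobenius norm, $\|\cdot\|_p$ for its $L^p$ norm, and $W_p$ for the Euclidean Wasserstein distance. Except in the SGD application, $c,C>0$ are absolute constants and $C_p$ depends only on $p$.

### 1.1 Previous results

The rates below refer to $S/\sqrt n$ with increments of order one.

Anastasiou, Balasubramanian and Erdogdu [1, Theorem 1] proved a multivariate martingale CLT under (Q) for test functions with Lipschitz gradient. For uniformly elliptic $V_k$, their rate is $d^2/\sqrt n$. They asked for Wasserstein and Kolmogorov versions.

For $d=1$, under (Q) and boundedness or ellipticity, the best known $W_1$ rate is $\log n/\sqrt n$; see Röllin [2], Dedecker, Merlevède and Rio [3], and Guo [4]. Srikant [5] and Wu, Wei and Rinaldo [6] obtained multivariate $W_1$ bounds with logarithmic losses.

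The strongest general result I know is due to Fang, Koike and Su [7]. Under (Q), uniform ellipticity and $3p$ moments, they prove
$$W_p=O(p\log n/\sqrt n).$$
Without ellipticity, or without (Q), their general moment bounds typically give $n^{-1/6}$. They ask whether the moment conditions and rates can be improved.

The rate $n^{-1/2}$ holds under more structure, such as independence (Bonis [8]) or an underlying uniformly ergodic Markov chain (Zhang and Xie [9]). I know of no earlier result deciding whether bounded martingales need a logarithm in Wasserstein distance.

### 1.2 New results

**Theorem 1 (exact rate).** Let $\beta>0$, $\Sigma\succeq0$ and $\ell=\log\det(I+\Sigma/\beta^2)$.

(a) If (Q) holds and $|X_k|\le\beta$ for all $k$, then
$$W_2(S,N(0,\Sigma))\le C\beta\sqrt\ell,\qquad W_p(S,N(0,\Sigma))\le C\beta\big(\sqrt{p\ell}+p\big)\quad(p\ge1).$$

(b) For every $d,\Sigma,\beta$ and every positive integer $n\ge2\operatorname{tr}\Sigma/\beta^2$, there are martingale differences with $|X_k|\le\beta$, $V_k=\Sigma/n$ and
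$$W_1(S,N(0,\Sigma))\ge c\beta\sqrt\ell .$$

(c) If in addition $d=1$ and $1\le p\le(\Sigma/\beta^2)^{1/3}$, there are martingale differences with $|X_k|\le\beta$, $V_k=\Sigma/n$ and
$$W_p(S,N(0,\Sigma))\ge c\beta\big(\sqrt{p\ell}+p\big).$$

Part (a) needs no ellipticity. For $\Sigma=nI$, $\beta^2=2d$ and $n\ge d^2$, the worst-case $W_1$ and $W_2$ errors of $S/\sqrt n$ have exact order $d\sqrt{\log(en)/n}$.

**Corollary 2 (convex sets).** If (Q) holds with $\Sigma=I$ and $|X_k|\le\beta\le1/2$, then for $Z\sim N(0,I)$,
$$\sup_{K\text{ convex, Borel}}|P(S\in K)-P(Z\in K)|\le Cd^{3/4}\beta\log(1/\beta).$$

For $\beta\asymp n^{-1/2}$, this extends Bolthausen's sharp one-dimensional rate $\log n/\sqrt n$ [10] to every dimension.

To remove (Q), define the remaining covariance and its innovations:
$$A_k=E_k\sum_{j>k}V_j,\qquad D_k=A_k-E_{k-1}A_k .$$
Then $A_0=\Sigma$, $A_n=0$ and $A_k=A_{k-1}-V_k+D_k$. Condition (Q) says exactly that all $D_k$ vanish.

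**Theorem 3 (general martingales).** Let $p\ge2$ and $X_k\in L^{p+2}$. Fix any deterministic $B\succ0$ and put
$$\Gamma_k=A_k+B,\qquad \tilde X_k=\Gamma_{k-1}^{-1/2}X_k,\qquad \psi_k=\big(E_{k-1}|X_k|^4\,E_{k-1}|\tilde X_k|^4\big)^{1/2}.$$
Then
$$W_p(S,N(0,\Sigma))\le C_p\Big\|\operatorname{tr}B+\sum_k\big(\psi_k+|\Gamma_{k-1}^{-1/2}D_k|^2\big)\Big\|_{p/2}^{1/2}+C_p\Big(\sum_k\|X_k\|_{p+2}^p\|\tilde X_k\|_{p+2}^2\Big)^{1/p}.$$

**Corollary 4.** Let $p\ge2$ and $a>0$. Suppose that $A_k\succeq a(n-k)I$ and $\|D_k\|_p\le K^2$ for all $k$. Suppose also that one of the following holds for all $k$:

- $\|X_k\|_{2p}\le K$;
- $\|X_k\|_{p+2}\le K$ and $\operatorname{tr}V_k\le K^2$ a.s.

Then
$$W_p\big(S/\sqrt n,\,N(0,\Sigma/n)\big)\le C_pK^2\sqrt{\frac{\log(en)}{an}}.$$

Compared with [7], this improves the rate, lowers the moment order, and allows the quadratic variation to fluctuate on the scale $\sqrt n$. In the elliptic setting of [1], with $\|X_k\|_4=O(\sqrt d)$, it gives $W_2=O(d\sqrt{\log n/n})$. By Theorem 1(b), this is optimal in both $d$ and $n$ for $n\ge d^2$.

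Finally, consider SGD:
$$\theta_k=\theta_{k-1}-\eta_kg(\theta_{k-1},\xi_k),\qquad \eta_k=\eta_1k^{-\alpha},$$
where the $\xi_k$ are i.i.d., $\theta_0$ is deterministic, $\eta_1>0$ and $0<\alpha<1$.

**Theorem 5 (averaged SGD).** Assume that:

- $Eg(\cdot,\xi)=\nabla f$, where $\nabla^2f\succeq\mu I$ for some $\mu>0$;
- $g(\cdot,\xi)$ is $C^2$, with first and second derivatives bounded uniformly in both arguments;
- at the minimizer $\theta^*$, the vector $g(\theta^*,\xi)$ has all moments and a nonsingular covariance.

Let $T_n=n^{-1/2}\sum_{k=1}^n(\theta_k-\theta^*)$. For every $p\ge1$ there is a constant $C$, independent of $n\ge2$, such that
$$W_p\big(T_n,\,N(ET_n,\operatorname{Cov}T_n)\big)\le C\sqrt{\log n/n}.$$

For the *limiting* Gaussian and $\alpha>1/2$, the sharp rate is $n^{1/2-\alpha}+n^{\alpha-1}\ge n^{-1/4}$ [7, 9, 11]. Theorem 5 shows that this slower rate comes entirely from the mean and covariance. For linear recursions, an $n^{-1/2}$ bound in convex distance is proved in [12].

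**Scope.** We treat only the Euclidean cost, whereas [7] allows $\ell_r$ costs. Theorem 3 needs at least four moments, so it does not contain the known third-moment bounds. I do not claim that the logarithm in Theorem 5 is necessary.

### 1.3 Method and credit

A continuous martingale with deterministic terminal quadratic variation is exactly Gaussian at its terminal time. We embed $S$ in a continuous martingale and multiply its increments by predictable matrices that steer the quadratic variation to a deterministic value. The resulting errors are martingale increments, so they add in squares. Lindeberg's method adds errors linearly, which is why it gives $\log n$ instead of $\sqrt{\log n}$.

Eldan, Mikulincer and Zhai [13] used martingale embeddings for the multivariate CLT with i.i.d. summands. Our potential is a constrained form of the variational formula for the Bures–Wasserstein distance; see [14]. The log-determinant telescoping is the standard elliptical potential argument. The lower bound combines adaptively chosen increment laws, in the spirit of [10], with classical Riesz products [15]. The need for linear growth in $p$ was already noted in [7].

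### 1.4 Standard inequalities

For a continuous vector martingale $M$ starting at zero and $p\ge2$, the Burkholder–Davis–Gundy (BDG) inequalities give
$$\|M_T\|_p\le C\sqrt p\,\|\operatorname{tr}\langle M\rangle_T\|_{p/2}^{1/2},\qquad \|\operatorname{tr}\langle M\rangle_T\|_{p/2}^{1/2}\le C_p\|M_T\|_p.\tag{1}$$
The constants do not depend on the dimension [16, 17], and the inequalities also hold conditionally.

For $q\ge1$, real martingale differences $\delta_k$ and nonnegative adapted $w_k$, we have [18]
$$\Big\|\max_k\Big|\sum_{j\le k}\delta_j\Big|\Big\|_q\le C_q\Big\|\Big(\sum_k\delta_k^2\Big)^{1/2}\Big\|_q,\tag{2}$$
$$\Big\|\sum_kw_k\Big\|_q\le C_q\Big\|\sum_kE_{k-1}w_k\Big\|_q+C_q\Big(\sum_kEw_k^q\Big)^{1/q}.\tag{3}$$

## 2. The coupling

### 2.1 A matrix potential

For $A,R\succ0$, define
$$\Phi(A,R)=\max_{0\prec H\preceq2I}\Big\{\operatorname{tr}\big((I-H)A\big)+\operatorname{tr}\big((I-H^{-1})R\big)\Big\}.$$
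The objective is strictly concave in $H$ and tends to $-\infty$ as $H$ approaches a singular matrix. Hence the maximizer $H(A,R)$ exists, is unique, and is continuous in $(A,R)$.

**Lemma 6.** Let $H=H(A,R)$ and $Y=I-H$, so that $\|Y\|_{\rm op}\le1$.

(i) We have $\Phi(A,A)=0$, $\ \operatorname{tr}(Y^2A)\le\Phi(A,R)$, and $\operatorname{tr}R\le2\Phi(A,R)+2\operatorname{tr}A$.

(ii) Let $0\preceq Q\preceq A/2$ and $A'\succ0$. Put $R'=R-HQH$ and $\Xi=A'+Q-A$. Then $R'\succ0$ and
$$\Phi(A',R')+\operatorname{tr}(Y^2Q)\le\Phi(A,R)+\operatorname{tr}(Y\Xi)+|A^{-1/2}\Xi|^2 .$$

*Proof.* Put $T=H^{-1}RH^{-1}$. First-order optimality gives
$$\operatorname{tr}\big((H'-H)(T-A)\big)\le0\qquad\text{for all }0\prec H'\preceq2I.\tag{4}$$
Taking $H'=H-\varepsilon vv^\top$ shows that $T\succeq A$.

(i) The first claim follows from $H+H^{-1}\succeq2I$. For the second, use $H^2-H=Y^2-Y$ and (4) with $H'=I$:
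$$\Phi(A,R)=\operatorname{tr}\big(Y(A-T)\big)+\operatorname{tr}(Y^2T)\ge\operatorname{tr}(Y^2A).$$
The third follows by evaluating the objective at $2I$.

(ii) We have $R'=H(T-Q)H$ and $T-Q\succeq A/2$, so $R'\succ0$. The objective for $(A',R')$, evaluated at $H$, equals
$$\Phi(A,R)+\operatorname{tr}(Y\Xi)-\operatorname{tr}(Y^2Q).$$
Let $H'=H+\delta$ be any admissible matrix. Since $HH'^{-1}H=H-\delta+\delta H'^{-1}\delta$, replacing $H$ by $H'$ changes this objective by
$$-\operatorname{tr}(\delta\Xi)+\operatorname{tr}\big(\delta(T-A)\big)-\operatorname{tr}\big(\delta H'^{-1}\delta(T-Q)\big).$$
The middle term is nonpositive by (4). Since $H'^{-1}\succeq I/2$ and $T-Q\succeq A/2$, the change is at most
$$|A^{1/2}\delta|\,|A^{-1/2}\Xi|-\tfrac14|A^{1/2}\delta|^2\le|A^{-1/2}\Xi|^2 .\qquad\square$$

### 2.2 Embedding

We may assume that $(\mathcal F_k)$ consists of the integer times of a Brownian filtration $(\mathcal F_t)$.

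To see this, collect $X_k$, $A_k$, $V_{k+1}$ and the two conditional moments in $\psi_{k+1}$ into one $\mathcal F_k$-measurable vector $O_k$. Using regular conditional distributions, realize each $O_k$ successively as a function of $O_1,\dots,O_{k-1}$ and the $k$th unit increment of a Brownian motion. This preserves the joint law. By the tower property, it also preserves the martingale property and the identities defining $V_k,A_k,D_k,\psi_k$.

Now $M_t=E[S\mid\mathcal F_t]$ is continuous, and $M_k-M_{k-1}=X_k$. For $t\in[k-1,k]$, put
$$Q_k(t)=\langle M\rangle_t-\langle M\rangle_{k-1},\qquad Q_k=Q_k(k).$$
Then $E_{k-1}Q_k=V_k$.

### 2.3 Steering the quadratic variation

Fix $B\succ0$ and let $\Gamma_k=A_k+B$. Let $\tau_k\in[k-1,k]$ be any stopping times such that
$$\hat Q_k:=Q_k(\tau_k)\preceq\tfrac12\Gamma_{k-1}.\tag{5}$$
Starting from $R_0=\Gamma_0$, define
$$H_k=H(\Gamma_{k-1},R_{k-1}),\qquad Y_k=I-H_k,\qquad R_k=R_{k-1}-H_k\hat Q_kH_k .$$
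The matrix $H_k$ is $\mathcal F_{k-1}$-measurable, and $R_k\succ0$ by Lemma 6. Set
$$r_k=\operatorname{tr}(Q_k-\hat Q_k),\qquad u_k=\operatorname{tr}(Y_k^2\hat Q_k)+r_k,\qquad L_k=\Phi(\Gamma_k,R_k)+\sum_{j\le k}u_j .$$
Then $L_0=0$ and $L_k\ge0$. With $\Xi_k=D_k+\hat Q_k-V_k$, Lemma 6(ii) gives
$$L_k-L_{k-1}\le\operatorname{tr}(Y_k\Xi_k)+|\Gamma_{k-1}^{-1/2}\Xi_k|^2+r_k.\tag{6}$$

**Lemma 7.** For $p\ge2$,
$$W_p(S,N(0,\Sigma))\le C\sqrt p\,\|L_n+\operatorname{tr}B\|_{p/2}^{1/2}.$$

*Proof.* For $t\le n$, let
$$N_t=\int_0^t\sum_k1_{(k-1,\tau_k]}(s)H_k\,dM_s .$$
On $[n,n+1]$, keep $M$ constant and put $N_t=N_n+R_n^{1/2}Z_{t-n}$, where $Z$ is an independent $d$-dimensional Brownian motion. Then $\langle N\rangle_{n+1}=R_0=\Sigma+B$.

For each $v\in\mathbb R^d$, the local martingale $\exp(iv\cdot N_t+\frac12v^\top\langle N\rangle_tv)$ is bounded. Hence $N_{n+1}\sim N(0,\Sigma+B)$.

Since $\Gamma_n=B$, Lemma 6(i) gives
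$$\operatorname{tr}\langle M-N\rangle_{n+1}=\sum_ku_k+\operatorname{tr}R_n\le2L_n+2\operatorname{tr}B .$$
Apply (1) to $M-N$, and use $W_p(N(0,\Sigma+B),N(0,\Sigma))\le C\sqrt{p\operatorname{tr}B}$. $\square$

## 3. Bounded increments

### Proof of Theorem 1(a)

By scaling, take $\beta=1$. Since $W_p\le W_2$ for $p\le2$, assume $p\ge2$.

Let $B=I$. Let $\tau_k$ be the first time at which $|\Gamma_{k-1}^{-1/2}Q_k(t)|=1/2$, or $k$ if there is none. Since $\Gamma_{k-1}\succeq I$, condition (5) holds. Put
$$z_k=|\Gamma_{k-1}^{-1/2}\hat Q_k|^2\le\tfrac14,\qquad b_k=\operatorname{tr}(\Gamma_{k-1}^{-1}V_k).$$
Under (Q), $\Gamma_k=\Gamma_{k-1}-V_k$. The inequality $x\le-\log(1-x)$ therefore gives
$$\sum_kb_k\le\sum_k\big(\log\det\Gamma_{k-1}-\log\det\Gamma_k\big)=\ell.\tag{7}$$

In Steps 1–3, fix $k$ and write $m_t=M_t-M_{k-1}$ for $t\in[k-1,k]$. Note that $|m_t|\le1$.

**Step 1: an energy inequality.** Let $Y$ be a symmetric $\mathcal F_{k-1}$-measurable matrix with $\|Y\|_{\rm op}\le1$. Put $a(t)=\operatorname{tr}(Y^2Q_k(t))$. For any stopping time $\sigma\in[k-1,k]$,
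$$E[a(k)-a(\sigma)\mid\mathcal F_\sigma]\le E[|YX_k|^2\mid\mathcal F_\sigma]\le1 .$$
Write $(a(k)-a(\sigma))^j=j\int_\sigma^k(a(k)-a(t))^{j-1}\,da(t)$. Optional projection and induction on $j\ge1$ give
$$E[(a(k)-a(\sigma))^j\mid\mathcal F_\sigma]\le j!\,E[a(k)-a(\sigma)\mid\mathcal F_\sigma]\le j!\,1_{\{\sigma<k\}}.\tag{8}$$

**Step 2: the quadratic and stopping terms.** Put $\tilde m=\Gamma_{k-1}^{-1/2}m$, so that $E_{k-1}|\tilde m_k|^2=b_k$. By Itô's formula,
$$\Gamma_{k-1}^{-1/2}\hat Q_k=\tilde m_{\tau_k}m_{\tau_k}^\top-\int_{k-1}^{\tau_k}d\tilde m\,m^\top-\int_{k-1}^{\tau_k}\tilde m\,dm^\top .$$
Because $|m|\le1$, each of the first two terms has conditional second moment at most $b_k$.

For the third, let $a(t)=\operatorname{tr}Q_k(t)$ and $x(t)=\sup_{s\le t}|\tilde m_s|^2$. Its conditional second moment is at most
$$E_{k-1}\int_{k-1}^k x\,da=E_{k-1}\int_{k-1}^k\big(a(k)-a(t)\big)\,dx(t)\le E_{k-1}x(k)\le4b_k,$$
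by (8) and Doob's inequality.

Thus $E_{k-1}z_k\le16b_k$, and Markov's inequality gives $P(\tau_k<k\mid\mathcal F_{k-1})\le64b_k$. By (8), $E_{k-1}r_k^j\le64\,j!\,b_k$. Since $z_k\le1/4$, we conclude that
$$E_{k-1}e^{(z_k+r_k)/2}\le1+Cb_k.\tag{9}$$

**Step 3: the linear term.** Put
$$y=\operatorname{tr}(Y_k^2Q_k),\qquad v=E_{k-1}y=E_{k-1}|Y_kX_k|^2,\qquad \zeta_k=\operatorname{tr}\big(Y_k(Q_k-V_k)\big)-\tfrac12y .$$
Then $y\le u_k$ and $E_{k-1}\zeta_k=-v/2$. By (8), $E_{k-1}y^j\le j!\,v$. Itô's formula gives
$$\operatorname{tr}(Y_kQ_k)=X_k\cdot Y_kX_k-2\int_{k-1}^km\cdot Y_k\,dm .$$

The first term is bounded in absolute value by $|Y_kX_k|\le1$. The stochastic integral has quadratic variation at most $y$. By (1), for $j\ge2$ its conditional $j$th absolute moment is at most
$$(Cj)^{j/2}E_{k-1}y^{j/2}\le(Cj)^jv .$$
Consequently $E_{k-1}|\zeta_k|^j\le(Cj)^jv$ for all $j\ge2$. Expanding the exponential, we find an absolute $\vartheta\in(0,1/4]$ such that
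$$E_{k-1}e^{\vartheta\zeta_k}\le1-\vartheta v/2+C\vartheta^2v\le1.\tag{10}$$

**Step 4: summation.** We have $D_k=0$ and $V_k\preceq I$. Hence
$$\operatorname{tr}(Y_k\Xi_k)\le\operatorname{tr}\big(Y_k(Q_k-V_k)\big)+r_k,\qquad |\Gamma_{k-1}^{-1/2}\Xi_k|^2\le2z_k+2b_k .$$
Summing (6) and using (7),
$$\tfrac12L_n\le L_n-\tfrac12\sum_ku_k\le\sum_k(\zeta_k+2z_k+2r_k)+2\ell .$$
By (9), (10) and Cauchy–Schwarz,
$$E_{k-1}\exp\big(\tfrac\vartheta2(\zeta_k+2z_k+2r_k)-Cb_k\big)\le1 .$$
Iterating this and using (7) again gives $Ee^{cL_n}\le e^{C\ell}$. Therefore $EL_n\le C\ell$ and $\|L_n\|_{p/2}\le C(\ell+p)$. Lemma 7 yields
$$W_2^2\le C(\ell+d),\qquad W_p^2\le Cp(\ell+d+p).\tag{11}$$

**Step 5: removing $d$.** Let $\Pi$ project onto the eigenspaces of $\Sigma$ with eigenvalue less than $1$. Both $\operatorname{rank}(I-\Pi)$ and $\operatorname{tr}(\Pi\Sigma)$ are at most $\ell/\log2$. Applying (11) in the range of $I-\Pi$ proves the required bounds for $(I-\Pi)S$.

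For the other component, $\|\Pi S\|_2^2=\operatorname{tr}(\Pi\Sigma)\le C\ell$. By (8),
$$E_{k-1}e^{\operatorname{tr}(\Pi Q_k)/2}\le1+\operatorname{tr}(\Pi V_k).$$
With (Q), this gives $Ee^{\operatorname{tr}\langle\Pi M\rangle_n/2}\le e^{C\ell}$. Hence (1) yields $\|\Pi S\|_p^2\le Cp(\ell+p)$.

Finally, $\|\Pi G\|_p^2\le Cp\ell$ for $G\sim N(0,\Sigma)$. The triangle inequality finishes the proof. $\square$

### Proof of Corollary 2

Take $p=2+\log(1/\beta)$. Then $\ell\le Cdp$, so $W_p(S,Z)\le C\beta\sqrt d\,p$. In an optimal coupling, with $\rho=eW_p(S,Z)$, Markov's inequality gives
$$P(|S-Z|>\rho)\le e^{-p}\le\beta .$$
The inner and outer $\rho$-shells of a convex set have standard Gaussian measure at most $4d^{1/4}\rho$, by Ball's theorem [19]. So the error is at most $\beta+4d^{1/4}\rho$. $\square$

## 4. General martingales

### Proof of Theorem 3

Assume the right-hand side is finite, and put $q=p/2$. Let $\tau_k$ be the first time at which $\operatorname{tr}(\Gamma_{k-1}^{-1}Q_k(t))=1/2$, or $k$ if there is none. Then (5) holds. Set
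$$a_k=\operatorname{tr}Q_k,\qquad \tilde a_k=\operatorname{tr}(\Gamma_{k-1}^{-1}Q_k),\qquad w_k=a_k\min(1,\tilde a_k).$$
Every $Q\succeq0$ satisfies $Q^2\preceq(\operatorname{tr}Q)Q$. Also, $r_k=0$ unless $\tilde a_k\ge1/2$. Therefore
$$|\Gamma_{k-1}^{-1/2}\hat Q_k|^2\le w_k,\qquad |\Gamma_{k-1}^{-1/2}V_k|^2\le\psi_k,\qquad r_k\le2w_k.\tag{12}$$
By Hölder's inequality and (1),
$$E_{k-1}w_k\le C\psi_k,\qquad Ew_k^q\le E[a_k^q\tilde a_k]\le C_p\|X_k\|_{p+2}^p\|\tilde X_k\|_{p+2}^2.\tag{13}$$

Define
$$\Psi_k=w_k+\psi_k+|\Gamma_{k-1}^{-1/2}D_k|^2,\qquad \Psi=\sum_k\Psi_k .$$
By (3) and (13), $\|\Psi\|_q^{1/2}$ is bounded by the right-hand side of the theorem. By Lemma 7, it remains to show that $\|L_n\|_q\le C_p\|\Psi\|_q$.

Let
$$\Xi_k'=\Xi_k-E_{k-1}\Xi_k=D_k+\hat Q_k-E_{k-1}\hat Q_k,\qquad \delta_k=\operatorname{tr}(Y_k\Xi_k').$$
The $\delta_k$ are martingale differences. Since $E_{k-1}\Xi_k=-E_{k-1}(Q_k-\hat Q_k)$, we have
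$$\operatorname{tr}(Y_kE_{k-1}\Xi_k)\le E_{k-1}r_k\le C\psi_k .$$
Thus (6) and (12) give
$$L_k-L_{k-1}\le\delta_k+C\Psi_k .$$
By Cauchy–Schwarz, Lemma 6(i), (12) and (13),
$$\delta_k^2\le\operatorname{tr}(Y_k^2\Gamma_{k-1})\,|\Gamma_{k-1}^{-1/2}\Xi_k'|^2\le CL_{k-1}\Psi_k .$$
In particular $L_k\le2L_{k-1}+C\Psi_k$, so $L^*=\max_kL_k$ belongs to $L^q$. Now (2) gives
$$\|L^*\|_q\le C_p\|(L^*\Psi)^{1/2}\|_q+C\|\Psi\|_q\le\tfrac12\|L^*\|_q+C_p\|\Psi\|_q .$$
Rearranging completes the proof. $\square$

### Proof of Corollary 4

Under either moment assumption, $\|E_{k-1}|X_k|^4\|_{p/2}\le K^4$. For the first, use Jensen's inequality. For the second, use
$$E_{k-1}|X_k|^4\le(\operatorname{tr}V_k)^{1-2/p}\big(E_{k-1}|X_k|^{p+2}\big)^{2/p}.$$
Take $B=aI$, so that $\Gamma_{k-1}\succeq a(n-k+2)I$. Since $anI\preceq\Sigma$, we have $\operatorname{tr}B=ad\le K^2$. With $x=K^2\log(en)/a\ge1$, Theorem 3 gives
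$$W_p(S,N(0,\Sigma))\le C_pK(1+x^{1/2}+x^{1/p})\le C_pKx^{1/2}.\qquad\square$$

## 5. Lower bounds

Take $\beta=1$. We first work in dimension one, with variance $\lambda=nv$ and $v\le1/2$. Let $\varepsilon_k$ be i.i.d. with
$$P(\varepsilon_k=1)=\tfrac{2v}3,\qquad P(\varepsilon_k=-\tfrac12)=\tfrac{4v}3,\qquad P(\varepsilon_k=0)=1-2v .$$
Their first three moments are $0$, $v$ and $v/2$.

We take $X_k=\sigma_k\varepsilon_k$, where the sign $\sigma_k\in\{\pm1\}$ is a function of $S_{k-1}=\sum_{j<k}X_j$. Then $|X_k|\le1$ and $V_k=v$. Let $Z\sim N(0,1)$ and $G=\sqrt\lambda Z$.

### 5.1 The construction

Assume $\lambda\ge\lambda_0$, a large absolute constant. Put
$$J=\lfloor(\log\lambda)/16\rfloor,\qquad \nu_j=3^j/\sqrt\lambda\quad(1\le j\le J).$$
For $p=1$ or $2\le p\le J$, let $a=\sqrt{p/J}$ and define
$$\varphi(x)=\begin{cases}\operatorname{Im}\prod_{j=1}^J(1+ia\cos\nu_jx),&p=1,\\[2pt] \prod_{j=1}^J(1+a\cos\nu_jx),&2\le p\le J.\end{cases}$$

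The function $\varphi$ has period $2\pi/\nu_1$. The sums $\sum_je_j\nu_j$ with $e_j\in\{-1,0,1\}$ are distinct, so the coefficient of $e^{i\nu_jx}$ in $\varphi$ is $a/2$. All frequencies have modulus at most $2\nu_J$, and the moduli of the coefficients sum to at most $2^J$. Since $54^J\le\lambda^{1/4}$,
$$\|\varphi'\|_\infty\le2\lambda^{-1/4},\qquad \|\varphi'''\|_\infty\le8\lambda^{-5/4}.\tag{14}$$

Let $h'=\varphi$, $h_s(x)=Eh(x+\sqrt sZ)$ and $s_k=(n-k)v$. Choose $\sigma_k$ to be the sign of $h_{s_k}'''(S_{k-1})$, with $\sigma_k=1$ at zero. We claim that
$$Eh(S)-Eh(G)\ge c\sqrt{pJ}.\tag{15}$$

Take $Z$ independent of the martingale. Lindeberg's telescoping sum and Taylor's formula give
$$\begin{aligned}Eh(S)-Eh(G)&=\sum_kE\big[h_{s_k}(S_{k-1}+X_k)-h_{s_k}(S_{k-1}+\sqrt vZ)\big]\\&=\frac v{12}\sum_kE|h_{s_k}'''(S_{k-1})|+O(\lambda\|\varphi'''\|_\infty).\end{aligned}$$
The function $|h_s'''|$ is $\|\varphi'''\|_\infty$-Lipschitz. By Theorem 1(a) and (14), replacing each $S_{k-1}$ by $\sqrt{(k-1)v}\,Z$ changes the total by $O(\lambda^{-1/4}\sqrt{\log\lambda})$.

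For $t\ge\lambda/2$, the law of $\sqrt tZ$ modulo $2\pi/\nu_1$ has density
$$1+2\sum_{m\ge1}e^{-tm^2\nu_1^2/2}\cos(m\nu_1x)\in[\tfrac12,2]\tag{16}$$
with respect to the uniform law, because $t\nu_1^2\ge9/2$.

Suppose $s_k\in[\nu_j^{-2},2\nu_j^{-2}]$. Then $s_k\le2\lambda/9$, so $(k-1)v\ge\lambda/2$. The mean absolute value of a periodic function dominates each of its Fourier coefficients. Hence (16) gives
$$E\big|h_{s_k}'''\big(\sqrt{(k-1)v}\,Z\big)\big|\ge\frac12\cdot\frac a2\,\nu_j^2e^{-s_k\nu_j^2/2}\ge\frac{a\nu_j^2}{4e}.$$
These $J$ intervals are disjoint. Since $\nu_j^{-2}\ge1\ge2v$, the $j$th contains at least $\nu_j^{-2}/(2v)$ of the points $s_k$. The main term is therefore at least $caJ=c\sqrt{pJ}$. For $\lambda_0$ large, this proves (15).

### 5.2 Proof of Theorem 1(b)

For $p=1$ we have $|\varphi|\le(1+1/J)^{J/2}\le\sqrt e$. Thus (15) gives $W_1(S,G)\ge c\sqrt{\log(1+\lambda)}$ when $\lambda\ge\lambda_0$.

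For $\lambda\le\lambda_0$, take all $\sigma_k=1$. Since $S\in\frac12\mathbb Z$,
$$W_1(S,G)\ge E\operatorname{dist}(G,\tfrac12\mathbb Z)\ge c\min(1,\sqrt\lambda)\ge c\sqrt{\log(1+\lambda)} .$$

In dimension $d$, rotate so that $\Sigma=\operatorname{diag}(\lambda_1,\dots,\lambda_d)$, and put $v_i=\lambda_i/n$. Since $\sum_i2v_i\le1$, there are i.i.d. vectors $\varepsilon_k$ whose $i$th coordinate has the above law with parameter $v_i$, and which have at most one nonzero coordinate.

Run the one-dimensional construction in each coordinate. Then $|X_k|\le1$ and $V_k=\Sigma/n$. For any coupling with $G\sim N(0,\Sigma)$, Jensen's inequality gives
$$E|S-G|\ge\Big(\sum_i\big(E|S^i-G^i|\big)^2\Big)^{1/2}\ge c\Big(\sum_i\log(1+\lambda_i)\Big)^{1/2}=c\sqrt\ell .\qquad\square$$

### 5.3 Proof of Theorem 1(c)

Part (b) covers the cases $p\le2$ and $\lambda\le\lambda_0$. Otherwise let $p'=p/(p-1)$, and couple $S$ and $G$ optimally for $W_p$.

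**Case $2\le p\le J$.** Here $\varphi\ge0$. Over one period, its mean is $1$ and its mean square is $(1+a^2/2)^J\le e^{p/2}$. Interpolation between $L^1$ and $L^2$, together with (16), gives $\|\varphi(G)\|_{p'}\le2\sqrt e$. By (15), Taylor's formula and Hölder's inequality,
$$c\sqrt{pJ}\le2\sqrt e\,W_p+\tfrac12\|\varphi'\|_\infty W_p^2 .$$
By (14) and part (a), the last term is $O(\lambda^{-1/4}\log^2\lambda)$. Hence $W_p\ge c\sqrt{pJ}\ge c(\sqrt{p\ell}+p)$.

**Case $J<p\le\lambda^{1/3}$.** Take all $\sigma_k=1$. For small $s$,
$$\log Ee^{sS}=\lambda\big(s^2/2+s^3/12+O(s^4)\big).$$
Let $t=\sqrt{p/\lambda}$, so that $t$ is small and $\lambda t^3\le1$. Using $pp'\le p+2$, we obtain
$$Ee^{tS}-Ee^{tG}\ge c\lambda t^3e^{p/2},\qquad \|e^{tS}\|_{p'}\le Ce^{p/2}.$$
By convexity, $e^{tS}-e^{tG}\le te^{tS}(S-G)$. Hölder's inequality now gives
$$W_p\ge c\lambda t^2=cp\ge c(\sqrt{p\ell}+p).\qquad\square$$

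## 6. Averaged SGD: proof of Theorem 5

We apply Theorem 3 to the Doob martingale of $S=\sum_{j=1}^n(\theta_j-E\theta_j)$. Assume $\theta^*=0$, $p\ge2$ and $n$ large. Constants may depend on the model, the step sizes, $\theta_0$ and the moment order, but not on $n$ or the time indices.

Put
$$\rho_{k,j}=\exp\Big(-\frac\mu2\sum_{i=k+1}^j\eta_i\Big),\qquad \omega_k=\min\{1,\eta_k(n-k+1)\}.$$
The sequence $\omega_k$ is nonincreasing. Comparison with integrals, using $\alpha<1$, gives
$$\sum_{i=k+1}^j\eta_i(\rho_{k,i}+\rho_{i,j})\le C,\qquad \sum_{j=k}^n\rho_{k,j}\le C\omega_k/\eta_k.\tag{17}$$

**Step 1: stability.** Let $\theta_j^k(x)$ be the iterate at time $j$ started from $x$ at time $k$. For $r\ge2$, use
$$|x+y|^r\le|x|^r+r|x|^{r-2}x\cdot y+C(|x|^{r-2}|y|^2+|y|^r).$$
Strong convexity and Young's inequality then give, for $\eta\le\eta_1$,
$$\begin{aligned}E|(I-\eta\nabla g(x,\xi))v|^r&\le(1-r\mu\eta+C\eta^2)|v|^r,\\ E|x-\eta g(x,\xi)|^r&\le(1-\tfrac34r\mu\eta+C\eta^2)|x|^r+C\eta^{1+r/2}.\end{aligned}$$
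Iterating, and using $\eta_i\to0$ and (17),
$$\|\nabla\theta_j^k(x)\|_r\le C\rho_{k,j},\qquad \|\theta_j^k(x)\|_r\le C\big(\rho_{k,j}|x|+\sqrt{\eta_{k+1}}\big).\tag{18}$$
In particular $\|\theta_j\|_r\le C$. Restarting at time $\lfloor n/4\rfloor$ gives
$$\|\theta_j\|_r\le Cn^{-\alpha/2}\qquad(j\ge n/3).\tag{19}$$

Differentiating the recursion twice and using independence of the $\xi_i$,
$$\|\nabla^2\theta_j^k(x)\|_1\le C\sum_{i=k+1}^j\rho_{i,j}\,\eta_i\,\rho_{k,i-1}^2\le C\rho_{k,j}.$$
Therefore $U_k(x)=E\sum_{j=k}^n\theta_j^k(x)$ satisfies
$$\sup_x\big(|\nabla U_k(x)|+|\nabla^2U_k(x)|\big)\le C\omega_k/\eta_k.\tag{20}$$
Differentiation under the expectation is justified because, for fixed $n$, these derivatives of the iterates are deterministically bounded.

**Step 2: increments and innovations.** The Doob increments are
$$X_k=U_k(\theta_k)-E_{k-1}U_k(\theta_k)=\chi_k(\theta_{k-1},\xi_k),$$
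where
$$\chi_k(x,\xi)=-\eta_kE'\int_0^1\nabla U_k\big(x-\eta_k(tg+(1-t)g')\big)(g-g')\,dt.\tag{21}$$
Here $g=g(x,\xi)$, $g'=g(x,\xi')$, and $E'$ integrates an independent copy $\xi'$. By (20),
$$\|\chi_k(x,\xi)\|_r+\|\nabla_x\chi_k(x,\xi)\|_r\le C\omega_k(1+|x|).$$
Hence $\mathsf V_j(x)=E[\chi_j(x,\xi)\chi_j(x,\xi)^\top]$ satisfies $|\nabla\mathsf V_j(x)|\le C\omega_j^2(1+|x|)^2$.

By the Markov property, $A_k=\mathsf A_k(\theta_k)$, where $\mathsf A_k(x)=\sum_{j>k}E\mathsf V_j(\theta_{j-1}^k(x))$. By (17) and (18),
$$|\nabla\mathsf A_k(x)|\le C\omega_k^3\eta_k^{-1}(1+|x|)^2 .$$
Also $\|D_k\|_r\le2\|\mathsf A_k(\theta_k)-\mathsf A_k(\theta_{k-1})\|_r$, and $\|\theta_k-\theta_{k-1}\|_{2r}\le C\eta_k$. Thus, for every $r$,
$$\|X_k\|_r+\|D_k\|_r\le C\omega_k.\tag{22}$$

**Step 3: nondegeneracy.** Let $F=\nabla^2f(0)$. For $n/2\le j\le i\le n$, put
$$P_{j,i}=\prod_{l=j+1}^i(I-\eta_lF),\qquad K_j=\eta_j\sum_{i=j}^nP_{j,i}.$$
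For large $n$,
$$(1-\eta_j\|F\|_{\rm op})^{i-j}I\preceq P_{j,i}\preceq\rho_{j,i}^2I,$$
and so $c\omega_jI\preceq K_j\preceq C\omega_jI$.

Variation of constants gives
$$E\nabla\theta_i^j(0)-P_{j,i}=-\sum_{l=j+1}^i\eta_lP_{l,i}\,E\Big[\big(\nabla^2f(\theta_{l-1}^j(0))-F\big)\nabla\theta_{l-1}^j(0)\Big].$$
By (17) and (18), this has norm at most $C\sqrt{\eta_j}\,\rho_{j,i}$. Summing over $i$ and using (20),
$$|\eta_j\nabla U_j(x)-K_j|\le C\omega_j(|x|+\sqrt{\eta_j}).$$
Substitution in (21) gives, for $|x|\le1$,
$$\|\chi_j(x,\xi)+K_jg(0,\xi)\|_2\le C\omega_j(|x|+\sqrt{\eta_j}).$$
The covariance of $g(0,\xi)$ is nonsingular. So there is a fixed $\delta>0$ such that, for large $n$,
$$\mathsf V_j(x)\succeq c\omega_j^2I\qquad(|x|\le\delta,\ j\ge n/2).$$
Consequently
$$A_{k-1}\succeq c\sum_{j\ge\max(k,n/2)}\omega_j^2\,P(|\theta_{j-1}|\le\delta\mid\mathcal F_{k-1})\,I.\tag{23}$$

**Step 4: conclusion.** Let $t_k=\sum_{j=k}^n\omega_j^2$. For large $n$, we have $\omega_j=1$ for all $j\le3n/4$. The weights $\omega_j^2$ in (23) therefore sum to at least $t_k/5$.

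By Markov's inequality, $A_{k-1}\succeq ct_kI$ outside an event of probability at most $2\max_{j\ge n/2}P(|\theta_{j-1}|>\delta)$. By (19), this probability decays faster than every power of $n$. With $B=I$ we always have $\Gamma_{k-1}\succeq I$, so
$$\|\Gamma_{k-1}^{-1/2}\|_r\le C(1+t_k)^{-1/2}\qquad\text{for every }r.$$

By (22) and Hölder's inequality, each of
$$\|\psi_k\|_{p/2},\qquad \|\Gamma_{k-1}^{-1/2}D_k\|_p^2,\qquad \|X_k\|_{p+2}^p\|\tilde X_k\|_{p+2}^2$$
is at most $C\omega_k^2/(1+t_k)$. Finally,
$$\sum_k\frac{\omega_k^2}{1+t_k}\le\log(1+t_1)\le\log(1+n).$$
Theorem 3 gives $W_p(S,N(0,\operatorname{Cov}S))\le C\sqrt{\log n}$. Dividing by $\sqrt n$ and translating by $ET_n$ completes the proof. $\square$

## References

1. A. Anastasiou, K. Balasubramanian, M. A. Erdogdu. Normal approximation for stochastic gradient descent via non-asymptotic rates of martingale CLT. *COLT* (2019).
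2. A. Röllin. On quantitative bounds in the mean martingale central limit theorem. *Statist. Probab. Lett.* 138 (2018).
3. J. Dedecker, F. Merlevède, E. Rio. Rates of convergence in the central limit theorem for martingales in the non stationary setting. *Ann. Inst. H. Poincaré Probab. Statist.* 58 (2022).
4. X. Guo. On the rate of convergence of the martingale central limit theorem in Wasserstein distances. arXiv:2407.16980.
5. R. Srikant. Rates of convergence in the central limit theorem for Markov chains, with an application to TD learning. arXiv:2401.15719.
6. W. Wu, Y. Wei, A. Rinaldo. Uncertainty quantification for Markov chain induced martingales with application to temporal difference learning. Preprint (2025).
7. X. Fang, Y. Koike, Z.-Y. Su. Martingale central limit theorems in $p$-Wasserstein distance. arXiv:2609.11557.
8. T. Bonis. Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. *Probab. Theory Related Fields* 178 (2020).
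9. Y. Zhang, Q. Xie. Gaussian approximation in Wasserstein-$p$: Markovian martingale differences and stochastic approximation. arXiv:2609.09480.
10. E. Bolthausen. Exact convergence rates in some martingale central limit theorems. *Ann. Probab.* 10 (1982).
11. D. Belomestny, A. Naumov, S. Samsonov. Lower bounds on inference complexity for Polyak–Ruppert averaged stochastic gradient descent. arXiv:2611.01155.
12. B. Butyrin, E. Moulines, A. Naumov, S. Samsonov. Sharp Gaussian approximation for Polyak–Ruppert averaged linear stochastic approximation. arXiv:2611.15442.
13. R. Eldan, D. Mikulincer, A. Zhai. The CLT in high dimensions: quantitative bounds via martingale embedding. *Ann. Probab.* 48 (2020).
14. R. Bhatia, T. Jain, Y. Lim. On the Bures–Wasserstein distance between positive definite matrices. *Expo. Math.* 37 (2019).
15. A. Zygmund. *Trigonometric Series*, 2nd ed. Cambridge University Press (1959).
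16. M. T. Barlow, M. Yor. Semi-martingale inequalities via the Garsia–Rodemich–Rumsey lemma, and applications to local times. *J. Funct. Anal.* 49 (1982).
17. O. Kallenberg, R. Sztencel. Some dimension-free features of vector-valued martingales. *Probab. Theory Related Fields* 88 (1991).
18. D. L. Burkholder. Distribution function inequalities for martingales. *Ann. Probab.* 1 (1973).
19. K. Ball. The reverse isoperimetric problem for Gaussian measure. *Discrete Comput. Geom.* 10 (1993).
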